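\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Global solutions of thin obstacle problems\\
and Riesz equilibria with unbounded support}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the global solutions with at most quadratic growth of the thin obstacle problem, and of its version for the fractional Laplacian of any order $0<\alpha<2$, in every dimension and with no assumption on the contact set. Apart from polynomials, they are given by one integral formula, whose parameter is a concave polynomial $q$ of degree at most two. The contact set is $\{q\geq0\}$ and it carries the charge $q_+^{1-\alpha/2}dx$. It is thus an ellipsoid, a paraboloid, a cylinder over one of these, a half-space, or the whole hyperplane. The earlier classification assumed a compact contact set. As a consequence we find all Riesz equilibria, of finite or infinite mass, in quadratic external fields for $d-2<s<d$.
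\end{abstract}

\section{Introduction}

The subject of this paper is Riesz equilibrium in $\R^d$ when the external field is quadratic and the total charge may be infinite. Let $0<\alpha<2$ and $s=d-\alpha$. For $s>0$, the equilibrium measure $\mu$ in an external field $Q$ is characterized by the Frostman conditions
\begin{equation}\label{frost}
U^\mu+Q\geq F\ \text{ on }\R^d,\qquad U^\mu+Q=F\ \text{ on }S_\mu,\qquad U^\mu(x):=\int\frac{d\mu(t)}{|x-t|^s},
\end{equation}
where $S_\mu$ is the support of $\mu$. Regard $\R^d$ as a hyperplane of $\R^{d+1}$ and let $Q$ be a polynomial. By \cite{CS}, the function $U^\mu+Q-F$ then extends to a solution of a thin obstacle problem in all of $\R^{d+1}$. For $\alpha=1$ this is the Signorini problem. Such \emph{global} solutions are also the limits of rescaled local solutions, which accounts for their role in the regularity theory of free boundaries, see \cite{ACS,CSS,FR}.

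For the classical obstacle problem, which corresponds to $\alpha=2$, the classification of global solutions took some ninety years. Compact contact sets with interior points are ellipsoids, see \cite{Dive,DF,FSa}. Unbounded ones were determined by Sakai \cite{Sakai} in the plane, by Eberle, Shahgholian and Weiss \cite{ESW} in high dimensions under a nondegeneracy condition, and by Eberle, Figalli and Weiss \cite{EFW} in general. They are half-spaces, paraboloids, and cylinders over ellipsoids or paraboloids.

For $0<\alpha<2$, the homogeneous solutions of degree at most two are known from \cite{ACS,CSS,GP}. Eberle, Ros-Oton and Weiss \cite{ERW} described the solutions with compact contact set by their polynomial asymptotics. For the Signorini problem, Eberle and Yu \cite{EY} proved that a compact contact set of a solution with at most quadratic growth is an ellipsoid, and that every ellipsoid occurs. Fern\'andez-Real and Yu \cite{FY} showed that contact sets lose this rigidity under faster growth, and they classified the solutions with bounded positivity set; Kitano \cite{Kit} has recently proved that this set is an ellipsoid when the growth is cubic. To our knowledge, the classification under quadratic growth with an unbounded contact set, that is, the counterpart of \cite{EFW}, has remained open, even for the Signorini problem in $\R^3$.

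We give this classification for all $d\geq1$ and $0<\alpha<2$. The plan comes from the work of Dragnev, Orive, Saff and Wielonsky \cite{DOSW} on unbounded conductors. There, an unknown equilibrium measure is compared with an explicit family. The behavior at infinity and the domination principle give an inequality between potentials, a theorem of de La Vall\'ee Poussin type turns it into an inequality between measures, and the parameter of the family is adjusted until the measures agree, see \cite[Theorem 3.2, Lemma 3.15 and Theorem 4.1]{DOSW}. Their equilibrium measures have finite mass, and in that case the scheme applies to our problem almost unchanged. For infinite mass we use the comparison of measures first between a solution and its own translates, which bounds the growth of the charge. The domination principle is then replaced by a three-ball inequality for differences of solutions, and $d+1$ parameters are adjusted at one large scale.

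Some other ideas are borrowed as well. The reduction to a single unbounded direction, followed by a comparison with paraboloid solutions, is the strategy of \cite{ESW,EFW}. We do not use the Alt--Caffarelli--Friedman formula or the fine expansions of potentials found there. The three-ball inequality is modeled on a lemma of L.~Simon \cite{Simon}, and the removal of slowly growing modes by moving in a family of exact solutions goes back to Allard and Almgren \cite{AA}.

Section \ref{main} contains the main results. In Section \ref{aux} we establish the comparison of measures, the convexity of global solutions and the three-ball inequality. The explicit solutions are examined in Section \ref{explicit}, and the proofs of the main results are completed in Section \ref{proofs}.

\section{Global solutions and main results}\label{main}

Throughout, $d\geq1$, $0<\alpha<2$, and
$$
s=d-\alpha,\qquad \sigma=\alpha/2,\qquad a=1-\alpha .
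$$
Points of $\R^{d+1}$ are written $X=(x,y)$, the hyperplane $\{y=0\}$ is identified with $\R^d$, and $B_R$ is the ball $\{|X|<R\}$. All functions on $\R^{d+1}$ are even in $y$. Lebesgue and Sobolev spaces and averages in $\R^{d+1}$ are taken with the weight $|y|^a$, and
$$
Lu:=\dv(|y|^a\nabla u).
$$

\begin{definition}
A \emph{global solution} is a continuous function $u\in H^1_{\rm loc}(\R^{d+1})$ such that $u\geq0$ on $\R^d$ and $\mu_u:=-Lu$ is a nonnegative measure supported on the \emph{contact set}
$$K_u:=\{x\in\R^d:\ u(x,0)=0\}.$$
\end{definition}

We are interested in the global solutions that satisfy
\begin{equation}\label{growth}
|u(X)|\leq C(1+|X|^2),\qquad X\in\R^{d+1}.
\end{equation}
Let $\mathcal Q$ be the set of concave polynomials on $\R^d$ of degree at most two that are positive somewhere. For $q\in\mathcal Q$, with quadratic part $-x\cdot Mx$, where $M$ is symmetric and $M\geq0$, put
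$$
\omega(t):=\det(I+tM)^{-1/2},\qquad
\Psi_t(X):=\min_{\xi\in\R^d}\Big\{\frac{|x-\xi|^2+y^2}{t}-q(\xi)\Big\},
$$
and
\begin{equation}\label{uq}
u_q(X):=\frac{1-\sigma}{4}\int_0^\infty\Big(\omega(t)\,\Psi_t(X)_+-\frac{y^2}{t}\Big)\,t^{\sigma-1}dt .
\end{equation}

\begin{theorem}\label{thm:exist}
For every $q\in\mathcal Q$, the function $u=u_q$ is a global solution satisfying \eqref{growth}, and
$$
K_{u}=\{q\geq0\},\qquad d\mu_{u}=q_+^{1-\alpha/2}\,dx .
$$
\end{theorem}

Our main result says that there are no others, except for polynomials.

\begin{theorem}\label{thm:main}
Let $u$ be a global solution satisfying \eqref{growth}. If $\mu_u=0$, then $u$ is a polynomial of degree at most two. Otherwise $u=u_q$ for a unique $q\in\mathcal Q$.
\end{theorem}

\begin{corollary}\label{cor:sets}
The contact set of a global solution satisfying \eqref{growth} is empty, or an affine subspace, or, up to a rigid motion, a product $E\times\R^{d-k}$, where $1\leq k\leq d$ and $E\subset\R^k$ is one of the sets
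$$
\Big\{\sum_{j=1}^k m_jx_j^2\leq1\Big\},\qquad \Big\{x_1\geq\sum_{j=2}^k m_jx_j^2\Big\},\qquad m_j>0 .
$$
All these sets occur. A nonzero solution whose contact set has interior points in $\R^d$ is determined by that set up to a positive factor.
\end{corollary}

\begin{remark}
For compact contact sets and $\alpha=1$, the geometric statement is the theorem of Eberle and Yu \cite{EY}; see \cite{ERW} for uniqueness in the compact case with general $\alpha$. The main new content of Theorem \ref{thm:main} is the case of unbounded contact sets that contain no line. We include the compact case because its proof is short.
\end{remark}

The known gap in the degrees of homogeneous solutions \cite{FS,CC} allows us to relax the growth condition.

\begin{corollary}\label{cor:growth}
Theorem \ref{thm:main} remains true if \eqref{growth} is replaced by $|u(X)|\leq C(1+|X|)^{\kappa}$ with some $\kappa<2+\alpha$. It fails for $\kappa=2+\alpha$.
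\end{corollary}

We now return to \eqref{frost}. Let $d\geq2$ and let $\mu$ be a positive measure on $\R^d$ with
\begin{equation}\label{integr}
\int\frac{d\mu(t)}{(1+|t|)^{s+2}}<\infty .
\end{equation}
Its potential may be identically infinite, so we renormalize it by subtracting an affine function of $x$ from the kernel:
\begin{equation}\label{renorm}
\widetilde U^\mu(X):=\int\Big(\frac1{|X-t|^s}-\mathbf 1_{\{|t|>1\}}\Big(\frac1{|t|^s}+\frac{s\,x\cdot t}{|t|^{s+2}}\Big)\Big)d\mu(t).
\end{equation}

\begin{corollary}\label{cor:riesz}
Let $d\geq2$ and $d-2<s<d$. For a positive measure $\mu\neq0$ on $\R^d$, the following are equivalent.
\begin{itemize}
\item[(i)] Condition \eqref{integr} holds, and there is a polynomial $Q$ of degree at most two such that $\widetilde U^\mu+Q\geq0$ on $\R^d$, with equality on $S_\mu$.
\item[(ii)] $d\mu=q_+^{1-\alpha/2}dx$ for some $q\in\mathcal Q$.
\end{itemize}
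\end{corollary}

\section{Auxiliary results}\label{aux}

A function $f\in H^1_{\rm loc}$ is a subsolution if $Lf\geq0$, and is $L$-harmonic if $Lf=0$. Off $\R^d$, $L$-harmonic functions are real analytic and obey the usual interior estimates on the ball of center $X$ and radius $|y|/2$. We use the following standard facts and their rescaled versions; see \cite{FKS} and \cite[Chapter 3]{HKM} for the first two, and \cite[Section 2]{CSS} for the third.

\begin{itemize}
\item[(P1)] If $f\geq0$ is a subsolution in $B_1$, $r<1$ and $\ell>0$, then
$$\sup_{B_r}f\leq C\|f\|_{L^\ell(B_1)},\qquad \|\nabla f\|_{L^2(B_r)}\leq C\|f\|_{L^2(B_1)}.$$
Subsolutions satisfy the maximum principle.
\item[(P2)] There is $\ell>0$ such that $\|f\|_{L^\ell(B_1)}\leq C\inf_{B_1}f$ whenever $f\geq0$ and $Lf\leq0$ in $\R^{d+1}$.
\item[(P3)] An $L$-harmonic function of polynomial growth in $\R^{d+1}$, even in $y$, is a polynomial.
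\end{itemize}
The $L$-harmonic polynomials of degree at most two are the sums of an affine function of $x$ and of
$$
p_A(X):=x\cdot Ax-\frac{\tr A}{1+a}\,y^2,\qquad A\ \text{symmetric}.
$$
We write
$$
u_R(X):=R^{-2}u(RX),\qquad D_zu:=u(\cdot+z)-u\quad(z\in\R^d),\qquad \|w\|_R:=\|w(R\,\cdot)\|_{L^2(B_1)},
$$
and $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(B_1)$. On the unit sphere $S^d$, $d\theta$ denotes surface measure multiplied by $|y|^a$.

Let $w\in H^1_{\rm loc}$ be continuous, let $-Lw=\mu$ be a measure, and let $P$ be an $L$-harmonic polynomial, homogeneous of degree $k$. Testing the equation with $\eta(|X|)P(X)$ gives Green's formula in the form
\begin{equation}\label{green}
\frac{d}{dR}\Big(R^{-k}\int_{S^d}w(R\theta)P(\theta)\,d\theta\Big)=-R^{-s-1-2k}\int_{B_R}P\,d\mu ,
\end{equation}
in the sense of distributions on $(0,\infty)$.

\subsection{Comparison of measures and convexity}

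If $f\in H^1_{\rm loc}$ is continuous and $Lf\geq0$ in the open set $\{f>0\}$, then $f_+$ is a subsolution. To see this, test with $\eta\min\{1,(f-\eps)_+/\eps\}$, where $\eta\geq0$, discard the term containing $|\nabla f|^2$, and let $\eps\to0$.

Part (ii) of the next lemma is the de La Vall\'ee Poussin theorem of \cite[Theorem 3.2]{DOSW} in the form that we need. The extension to $\R^{d+1}$ makes its proof local, so that no condition on the masses is required.

\begin{lemma}\label{lem:dlvp}
Let $u$ and $v$ be global solutions. Then
\begin{itemize}
\item[(i)] $(u-v)_+$ and $(u-v)_-$ are subsolutions;
\item[(ii)] if $u\geq v$ in $\R^{d+1}$, then $\mu_u\leq\mu_v$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $\{u>v\}$ does not meet $K_u$, so $L(u-v)=\mu_v\geq0$ there. This proves (i), by symmetry. In (ii), $u-v=(u-v)_+$, so $\mu_v-\mu_u=L(u-v)\geq0$.
\end{proof}

Taking $v=0$, we see that (P1) applies to $u_\pm$. Hence, under \eqref{growth}, every sequence $R_n\to\infty$ has a subsequence along which $u_{R_n}$ converges weakly in $H^1_{\rm loc}$, locally boundedly, and in $C^2_{\rm loc}$ off $\R^d$.

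The convexity in the next lemma is well known in this subject, compare \cite{ACS,CSS,EY}. We prove it under our hypotheses.

\begin{lemma}\label{lem:convex}
Let $u$ be a global solution satisfying \eqref{growth}.
\begin{itemize}
\item[(i)] For each $y$, the function $u(\cdot,y)$ is convex. In particular, $K_u$ is convex.
\item[(ii)] $\mu_u$ has a locally bounded density on $\R^d$. If $\mu_u\neq0$, then $K_u$ has interior points in $\R^d$.
\item[(iii)] If $K_u$ contains a half-line with direction $e$, then $u$ is nonincreasing in the direction $e$ throughout $\R^{d+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $z\in\R^d$ and let $f=2u-u(\cdot+z)-u(\cdot-z)$. The set $\{f>0\}$ does not meet $K_u$, so $Lf\geq0$ there and $f_+$ is a subsolution. For $R\geq1+|z|$, the interior estimates give $|f|\leq C|z|^2R^2/y^2$ in $B_R$. Applying (P1) to $f_+(R\,\cdot)$ with $2\ell<1+a$, we find that $m:=\sup f_+<\infty$.

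Suppose that $m>0$. By (P2), applied to $m-f_+$, the functions $f(R\,\cdot)$ tend to $m$ locally in measure as $R\to\infty$. Let $u_\infty$ be the limit of a sequence $u_{R_n}$ as above. Off $\R^d$ we have $f(R_n\,\cdot)\to-\partial_z^2u_\infty$. Hence $\partial_z^2u_\infty=-m$ there, and
$$
2u_\infty=u_\infty(\cdot+kz)+u_\infty(\cdot-kz)+mk^2,\qquad k=1,2,\dots
$$
The trace of $u_\infty$ on $\R^d$ is nonnegative, by weak convergence. It is therefore at least $mk^2/2$ almost everywhere for each $k$, which is absurd. Thus $f\leq0$, and (i) follows.

(ii) Test $-Lu=\mu_u$ with $\varphi(x)\eta(y)$, where $\varphi,\eta\geq0$, and use $\Delta_xu\geq0$. This gives
$$
\eta(0)\int\varphi\,d\mu_u\leq\int |y|^a\,\partial_yu\;\varphi(x)\,\eta'(y)\,dX .
$$
Letting $\eta$ tend to the indicator function of a symmetric interval, we get
\begin{equation}\label{dens}
0\leq d\mu_u\leq-2y^a\,\partial_yu(x,y)\,dx\qquad\text{for every }y>0 .
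\end{equation}
This bounds the density. If $\mu_u\neq0$, the convex set $K_u$ has positive Lebesgue measure, hence interior points.

(iii) By \eqref{dens}, $u(x,y)\leq u(x,0)$. So $u(\cdot,y)$ is a finite convex function that is bounded above on a half-line with direction $e$. Such a function is nonincreasing in that direction everywhere.
\end{proof}

\subsection{Homogeneous functions outside a cone}\label{cones}

In the rest of this section, $\Gamma\neq\{0\}$ is a closed convex cone in $\R^d$, with vertex $0$, that contains no line. Consider the form $\int_{S^d}|\nabla_\theta\phi|^2d\theta$ on the closure in $H^1(S^d)$ of the Lipschitz functions, even in $y$, that vanish near $\Gamma\cap S^d$. It has eigenvalues $\Lambda_0\leq\Lambda_1\leq\cdots$ tending to infinity and a complete orthogonal system of eigenfunctions $\phi_j$. Let $\gamma_j$ be the larger root of $\gamma(\gamma+s)=\Lambda_j$, and put $Z_j(r\theta):=r^{\gamma_j}\phi_j(\theta)$, normalized by $\|Z_j\|_1=1$.

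When $\Gamma$ is the ray $[0,\infty)e_1$, we write $x=(x_1,x')$ and set
\begin{equation}\label{modes}
\beta:=\max\Big\{0,\frac{1-s}2\Big\},\qquad
\Phi_0:=(|X|-x_1)^\beta,\qquad
\Phi_1:=-\frac{x_1+\beta|X|}{1-\beta^2}\,\Phi_0 .
\end{equation}
For $s\geq1$ this means $\Phi_0=1$ and $\Phi_1=-x_1$. Note that $\beta=\sigma$ if $d=1$, and $\beta<1/2$ if $d\geq2$. In all cases
\begin{equation}\label{dPhi}
\partial_1\Phi_1=-\Phi_0 .
\end{equation}

\begin{lemma}\label{lem:spec}
\begin{itemize}
\item[(i)] We have $0\leq\gamma_0<1\leq\gamma_1$ and $\gamma_{d+1}\geq2$, and we may take $Z_0>0$ off $\R^d$.
\item[(ii)] If $\Gamma=[0,\infty)e_1$, the $Z_j$ with $\gamma_j<2$ span the same space as the functions $\Phi_0$; $x_2,\dots,x_d$; and $\Phi_1$, whose degrees are $\beta$, $1$ and $1+\beta$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Without the vanishing condition, the eigenvalues are $k(k+s)$, $k=0,1,\dots$, with multiplicities $1$ and $d$ for $k=0$ and $k=1$. Indeed, the spherical part of $L$ acts triangularly on polynomials even in $y$, and these are dense. The min--max principle now gives $\gamma_1\geq1$ and $\gamma_{d+1}\geq2$.

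Choose a unit vector $b\in\R^d$ with $b\cdot x\geq0$ on $\Gamma$. The function $(b\cdot x)_-$ lies in the domain of the form and has Rayleigh quotient $1+s$. It is not smooth in $\{y>0\}$, so it is not an eigenfunction. Hence $\Lambda_0<1+s$, that is, $\gamma_0<1$. Thus $\Lambda_0$ is simple. Since $|\phi_0|$ also minimizes the quotient, the last assertion follows from the strong maximum principle.

(ii) Put $\mathcal L=|y|^{-a}L$ and $g=|X|-x_1$. Then $|\nabla g|^2=2g/|X|$ and $\mathcal Lg=(s+1)/|X|$. Off $\Gamma$ it follows that
$$
\mathcal Lg^\beta=\beta(2\beta+s-1)\frac{g^{\beta-1}}{|X|}=0,\qquad
\mathcal L\big((x_1+\beta|X|)g^\beta\big)=\beta(2\beta+s-1)\frac{g^{\beta}}{|X|}=0 .
$$
A cap of radius $r$ about $e_1$ has $d\theta$-measure comparable to $r^{s+1}$. If $s\geq1$, logarithmic cut-offs show that the vanishing condition at $e_1$ is void. If $s<1$, then $\Phi_0$ and $\Phi_1$ vanish at $e_1$ like $r^{1-s}$ and have finite energy, and $x_2,\dots,x_d$ also vanish there. In both cases we have $d+1$ independent eigenfunctions of degree less than two. By (i) there are no more.
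\end{proof}

\subsection{A three-ball inequality}

\begin{definition}
For $\delta>0$, let $\CC_\delta$ be the set of continuous $w\in H^1_{\rm loc}(\R^{d+1})$ such that
\begin{itemize}
\item $w_+$ and $w_-$ are subsolutions,
\item $w=0$ on $\Gamma\setminus B_\delta$,
\item $Lw=0$ outside $N_\delta:=\{x\in\R^d:\ \dist(x,\Gamma)\leq\delta(1+|x|)\}$.
\end{itemize}
We call $w$ \emph{admissible} if it has polynomial growth and, for every $\delta>0$, $w(R\,\cdot)\in\CC_\delta$ for all large $R$.
\end{definition}

The set $\CC_\delta$ is not a linear space, but it is invariant under $w\mapsto cw(R\,\cdot)$ for $c\in\R$ and $R\geq1$. By analyticity off $\R^d$, a member of $\CC_\delta$ that vanishes on a ball vanishes identically.

\begin{lemma}\label{lem:comp}
Let $w_n\in\CC_{\delta_n}$, where $\delta_n\to0$, and let $\|w_n\|_r$ be bounded for some $r>0$. Then a subsequence converges in $B_r$ to a function $W$, locally boundedly, pointwise off $\R^d$, and in $L^2_{\rm loc}$. Moreover, for suitable constants $c_j$,
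\begin{equation}\label{expan}
W=\sum_jc_jZ_j,\qquad \|W\|_\rho^2=\sum_jc_j^2\rho^{2\gamma_j},\quad 0<\rho\leq r .
\end{equation}
\end{lemma}

\begin{proof}
By (P1), the $w_n$ are bounded in $L^\infty$ and in $H^1$ on smaller balls. Together with the interior estimates, this gives the stated convergence, and also weak convergence in $H^1_{\rm loc}(B_r)$. Thus $LW=0$ in $B_r\setminus\Gamma$.

If $\eta\in C_c^\infty(B_r\setminus\{0\})$, then $\eta w_n\in H^1_0(B_r\setminus\Gamma)$ for large $n$, so $\eta W$ belongs to this space too. We may therefore test the equation with radial multiples of $\phi_j$ and use the eigenvalue equation on almost every sphere. We find that $f_j(\rho)=\int W(\rho\theta)\phi_j\,d\theta$ solves $(\rho^{s+1}f_j')'=\Lambda_j\rho^{s-1}f_j$. The exponents of this equation are $\gamma_j$ and $-s-\gamma_j$. The second is negative, because $s>0$ if $d\geq2$, while $s+\gamma_j\geq s+\sigma>0$ if $d=1$. As $f_j$ is bounded near $0$, it is a multiple of $\rho^{\gamma_j}$, and \eqref{expan} follows.
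\end{proof}

\begin{lemma}\label{lem:three}
Let $\kappa$ be a real number different from all $\gamma_j$. There is $\delta=\delta(\kappa)>0$ such that $w\in\CC_\delta$ satisfies $\|w\|_2\geq2^\kappa\|w\|_1$ in each of the following cases:
\begin{itemize}
\item[(a)] $\|w\|_1\geq2^\kappa\|w\|_{1/2}$;
\item[(b)] $\langle w,Z_j\rangle=0$ whenever $\gamma_j<\kappa$.
\end{itemize}
Consequently, if $w\in\CC_\delta$ satisfies (b) and $\|w\|_R=o(R^\kappa)$ as $R\to\infty$, then $w=0$.
\end{lemma}

\begin{proof}
Otherwise there are $w_n\in\CC_{1/n}$, all satisfying (a) or all satisfying (b), with $\|w_n\|_1=1$ and $\|w_n\|_2<2^\kappa$. The limit given by Lemma \ref{lem:comp} has
$$\sum c_j^2=1,\qquad \sum c_j^2\,4^{\gamma_j-\kappa}\leq1 .$$
In case (b), $c_j=0$ unless $\gamma_j>\kappa$, a contradiction. In case (a), also $\sum c_j^24^{\kappa-\gamma_j}\leq1$. This is impossible, since $4^t+4^{-t}>2$ for $t\neq0$.

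For the last assertion, use (b) once and then apply (a) to $w(2^k\,\cdot)$ for $k=1,2,\dots$ This gives $\|w\|_{2^k}\geq2^{k\kappa}\|w\|_1$, whence $\|w\|_1=0$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $w\neq0$ be admissible. There is a number $\gamma=\ord w$, equal to one of the $\gamma_j$, such that $\|w\|_R=R^{\gamma+o(1)}$ as $R\to\infty$. Every sequence $R_n\to\infty$ has a subsequence along which $w(R_n\,\cdot)/\|w\|_{R_n}$ converges on every ball, as in Lemma \ref{lem:comp}, to a nonzero combination of the $Z_j$ with $\gamma_j=\gamma$.
\end{lemma}

We call these limits the \emph{blow-downs} of $w$.

\begin{proof}
Let $\gamma=\limsup_{R\to\infty}\log\|w\|_R/\log R$. It is finite, and nonnegative by (P1). Put $\chi(R)=\log_2(\|w\|_{2R}/\|w\|_R)$ and take $\kappa$ different from all $\gamma_j$. By Lemma \ref{lem:three}(a), there is $R_0$ such that
$$
R\geq R_0,\quad \chi(R)\geq\kappa\quad\Longrightarrow\quad\chi(2R)\geq\kappa .
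$$
If $\kappa>\gamma$, it follows that $\chi<\kappa$ on $[R_0,\infty)$. If $\kappa<\gamma$, then for each $R\in[R_0,2R_0]$ there is $k\geq0$ with $\chi(2^kR)>\kappa$, since otherwise $\|w\|_\rho=O(\rho^\kappa)$. By continuity and compactness, finitely many values of $k$ suffice. Hence $\chi(R)\geq\kappa$ for all large $R$.

Thus $\chi(R)\to\gamma$, which gives the asymptotics of $\|w\|_R$. Lemma \ref{lem:comp} applies on every ball, and the limit satisfies $\|W\|_{2^k}=2^{k\gamma}$ for all $k\in\mathbb Z$. By \eqref{expan}, only terms with $\gamma_j=\gamma$ occur in it.
\end{proof}

\section{Solutions generated by concave polynomials}\label{explicit}

For $q=1-\sum x_j^2/a_j^2$ one finds
$$
\Psi_t(X)=\sum_j\frac{x_j^2}{a_j^2+t}+\frac{y^2}{t}-1 .
$$
Thus \eqref{uq} is an adaptation of Dirichlet's classical integral over confocal quadrics for the potential of an ellipsoid. Writing $\Psi_t$ as a minimum keeps the formula meaningful when the ellipsoid degenerates.

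The map $q\mapsto u_q$ commutes with rigid motions of $\R^d$ and with the addition of variables on which $q$ does not depend. Directly from \eqref{uq},
\begin{equation}\label{scal}
(u_q)_R=u_{q_R},\quad\text{where }q_R(x)=R^{-2}q(Rx),\qquad\text{and}\qquad u_{cq}=c^{1-\sigma}u_q,\quad c>0 .
\end{equation}
The quadratic behavior at infinity can be prescribed.

\begin{proposition}\label{prop:A}
For $q\in\mathcal Q$ we have $(u_q)_R\to p_{A(M)}$ pointwise as $R\to\infty$, where
$$
A(M):=\frac{1-\sigma}4\int_0^\infty M(I+tM)^{-1}\omega(t)\,t^{\sigma-1}dt .
$$
Every symmetric matrix $A\geq0$ equals $A(M)$ for some $M\geq0$ with $\ker M=\ker A$.
\end{proposition}

The unbounded cases are of the following two kinds, up to cylinders.

\medskip\noindent
\textbf{Case (i). Affine $q$.} For $q=1$ we get $u_q=-|y|^\alpha/(2\alpha)$, with contact set $\R^d$. For $q=x_1$ we get the familiar half-space solution, homogeneous of degree $1+\sigma$.

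\medskip\noindent
\textbf{Case (ii). Paraboloids.} For $d\geq2$ and $q=x_1-\sum_{j\geq2}m_jx_j^2$, with all $m_j>0$,
$$
u_q(x,0)=\frac{1-\sigma}4\int_0^\infty\Big(\sum_{j\geq2}\frac{m_jx_j^2}{1+tm_j}-x_1-\frac t4\Big)_+\frac{t^{\sigma-1}\,dt}{\prod_{j\geq2}\sqrt{1+tm_j}} .
$$
At $x=-re_1$, as $r\to\infty$, this is of order $r$ if $s>1$, of order $r\log r$ if $s=1$, and of order $r^{(3-s)/2}$ if $s<1$. The Signorini problem in $\R^3$ is the borderline case $s=1$. The proof below treats the three regimes together, since it only uses the exponent $1+\beta$.

\section{Proofs}\label{proofs}

\subsection{Proofs of Theorem \ref{thm:exist} and Proposition \ref{prop:A}}

\noindent\textbf{Proof of Theorem \ref{thm:exist}.}
Computing the minimum gives $\Psi_t=\psi_t(x)+y^2/t$, where
$$
\psi_t=-q-\frac t4\,\nabla q\cdot(I+tM)^{-1}\nabla q
$$
is smooth for $t\geq0$. We have $\nabla\psi_t=-(I+tM)^{-1}\nabla q$, and therefore
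\begin{equation}\label{HJ}
\partial_t\Psi_t=-\tfrac14|\nabla\Psi_t|^2,\qquad \omega\,\Delta\psi_t=-4\omega' .
\end{equation}
Fix $\xi_0$ with $q(\xi_0)>0$, so that $\Psi_t\leq|X-\xi_0|^2/t-q(\xi_0)$. We use this for $t\geq1$. For $t\leq1$ we use $|(\Psi_t)_+-y^2/t|\leq|\psi_t|$ and $1-\omega\leq Ct$. The result is
\begin{equation}\label{dom}
\big|\omega(t)\Psi_t(X)_+-y^2/t\big|\leq C(1+|X|^2)\min\{1,1/t\}.
\end{equation}
So $u_q$ is continuous and satisfies \eqref{growth}. On $\R^d$ it is nonnegative. Since $\psi_t$ is nonincreasing in $t$ and $\psi_0=-q$, it vanishes there exactly on $\{q\geq0\}$.

Let $y>0$. The function $t\mapsto\Psi_t(X)$ has a negative derivative and a unique zero $T=T(X)$. This zero is smooth in $X$, and $T\leq|X-\xi_0|^2/q(\xi_0)$. For $V=4u_q/(1-\sigma)$ we have
$$
V=\int_0^T\Big(\omega\psi_t+y^2\,\frac{\omega-1}t\Big)t^{\sigma-1}dt-\frac{y^2T^{\sigma-1}}{1-\sigma}.
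$$
In the first derivatives the terms containing $\nabla T$ cancel, because $\Psi_T=0$:
\begin{equation}\label{grad}
\nabla_xV=\int_0^T\omega\,\nabla\psi_t\,t^{\sigma-1}dt,\qquad
\partial_yV=2y\Big(\int_0^T(\omega-1)t^{\sigma-2}dt-\frac{T^{\sigma-1}}{1-\sigma}\Big).
\end{equation}
By \eqref{HJ}, $\nabla\Psi_t\cdot\nabla T=4$ at $t=T$. As $2(1+a)=4(1-\sigma)$, a second differentiation gives
$$
y^{-a}LV=-4\int_0^T\big((\omega-1)t^{\sigma-1}\big)'dt-4T^{\sigma-1}+4\omega(T)T^{\sigma-1}=0 .
$$

The quotient $y^2/T=-\psi_T(x)$ is bounded on bounded sets. Let $y\to0$. If $q(x)>0$, then $y^2/T\geq q(x)$, so $T\to0$ and $y^2/T\to q(x)$. If $q(x)<0$, then $\psi_0(x)>0>\psi_T(x)$, so $T$ stays away from $0$ and $y^2/T\to0$. By \eqref{grad}, $\nabla_xu_q$ and $y^a\partial_yu_q$ are bounded on bounded sets, and
$$
\lim_{y\to0+}y^a\partial_yu_q=-\tfrac12\,q_+^{1-\sigma}\qquad\text{a.e.\ on }\R^d .
$$
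Hence $u_q\in H^1_{\rm loc}$. An integration by parts over $\{|y|>\eps\}$, with $\eps\to0$, gives $-Lu_q=q_+^{1-\sigma}dx$. \qed

\medskip\noindent\textbf{Proof of Proposition \ref{prop:A}.}
The bound \eqref{dom} holds for $q_R$ uniformly in $R\geq1$. The corresponding functions $\Psi_t$ tend to $x\cdot M(I+tM)^{-1}x+y^2/t\geq0$. By \eqref{scal} and dominated convergence, $(u_q)_R$ tends to $x\cdot A(M)x$ plus a multiple of $y^2$. The limit is $L$-harmonic off $\R^d$, so it is $p_{A(M)}$.

For the second assertion we may assume that $A={\rm diag}(A_1,\dots,A_k,0,\dots,0)$, with $k\geq1$ and $A_j>0$. For $m\in(0,\infty)^k$ put
$$
J(m)=\frac{1-\sigma}2\int_0^\infty\Big(1-\prod_{j=1}^k(1+tm_j)^{-1/2}\Big)t^{\sigma-2}dt-\sum_{j=1}^kA_j\log m_j .
$$
Keeping one factor of the product at a time, we get $J(m)\geq\sum_j(cm_j^{1-\sigma}-A_j\log m_j)$ with $c>0$. So $J$ attains its minimum. The equations $m_j\partial_jJ=0$ say that $A(M)=A$ for $M={\rm diag}(m_1,\dots,m_k,0,\dots,0)$. \qed

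\subsection{Proof of Theorem \ref{thm:main}}

If $\mu_u=0$, apply (P3). Suppose from now on that $\mu:=\mu_u\neq0$, and write $K=K_u$. The uniqueness of $q$ follows from the formula for the density in Theorem \ref{thm:exist}.

By Lemma \ref{lem:convex}, $K$ is convex and has interior points. If it contains a line, then $u$ is constant in that direction, by Lemma \ref{lem:convex}(iii). For $d=1$ this gives $u=-c|y|^\alpha$ with $c>0$, which is $u_q$ for a constant $q$. For $d\geq2$ it reduces the problem to dimension $d-1$. By induction, we may assume that \emph{$K$ contains no line}.

\medskip\noindent
\textbf{Step 1. Compact contact sets.}
Let $G$ be the fundamental solution of $-L$ with pole at $0$, a multiple of $|X|^{-s}$, or of $\log|X|$ if $s=0$; see \cite{CS}. Since $s>-1$, $\nabla G$ tends to $0$ at infinity. The density of $\mu$ is bounded, so $G*\mu$ is continuous and belongs to $H^1_{\rm loc}$. By (P3), $u=P+G*\mu$, where $P$ is the sum of some $p_A$ and an affine function of $x$. As $u\geq0$ on $\R^d$, we have $A\geq0$.

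Suppose that $Ae=0$ with $e\neq0$, and let $x_0\in K$. The derivative of the convex function $t\mapsto u(x_0+te,0)$ has the same limit at $+\infty$ and at $-\infty$. So this function is affine. Being nonnegative and zero at $t=0$, it vanishes identically, and $K$ contains a line. Therefore $A>0$, and after a translation $P-p_A$ is constant.

Choose $M>0$ with $A(M)=A$. Choose $r>0$ so that $v=u_q$, with $q=r-x\cdot Mx$, satisfies $\mu_v(\R^d)=\mu(\R^d)$. By Proposition \ref{prop:A} and the symmetry $x\mapsto-x$, the function $v-G*\mu_v-p_A$ is constant too. The masses being equal, $u-v$ has a finite limit at infinity. So one of the subsolutions $(u-v)_\pm$ tends to $0$ at infinity, and vanishes by the maximum principle. By Lemma \ref{lem:dlvp}(ii), the measures $\mu$ and $\mu_v$ are ordered, hence equal. Then $u-v$ is constant, and it vanishes on $S_\mu$. Thus $u=v$.

\medskip
In the remaining steps $K$ is unbounded. We place the origin in its interior and let
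$$\Gamma=\{e\in\R^d:\ K+e\subset K\}$$
be its recession cone. This cone satisfies the assumptions of Section \ref{cones}, it is contained in $K$, and $\dist(x,\Gamma)=o(|x|)$ as $|x|\to\infty$ in $K$. By Lemma \ref{lem:dlvp}(i), it follows that $D_zu$ is admissible for each $z\in K$, uniformly for bounded $z$. Also, $D_zu\neq0$ for $z\neq0$, since $K$ contains no line. Fix a unit vector $e\in\Gamma$.

\medskip\noindent
\textbf{Step 2. Growth of the charge.} \emph{There is $\gamma\in(0,1)$ such that}
\begin{equation}\label{mass}
\mu(B_R)\leq CR^{s+1+\gamma},\qquad R\geq1 .
\end{equation}

By Lemma \ref{lem:convex}(iii), $h:=-D_eu$ is nonnegative. Its blow-downs are nonnegative and nonzero, so they are not orthogonal to $Z_0$. Hence
\begin{equation}\label{ordh}
\ord h=\gamma_0<1 .
\end{equation}
Fix $\gamma\in(\gamma_0,1)$. By (P1), $h\leq CR^\gamma$ on $B_R$.

Let $\rho$ be the density of $\mu$. By Lemma \ref{lem:dlvp}(ii), the measure
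$$\nu:=Lh=(\rho(x+e)-\rho(x))\,dx$$
is nonnegative. In particular, $\mu$ has infinite mass. Integrating a radial cut-off function against $\nu$, and moving $L$ onto the cut-off, gives $\nu(B_R)\leq CR^{s+\gamma}$.

Some point $-te$, $t>0$, lies outside $K$. Separating it from $K$, we obtain $b\in\R^d$ such that $b\cdot e>0$ and $b\cdot x$ is bounded below on $K$. So there is an integer $k\leq CR$ such that $x-ke\notin K$ for all $x\in B_R\cap\R^d$. For almost all these $x$,
$$
\rho(x)=\sum_{i=1}^k\big(\rho(x-ie+e)-\rho(x-ie)\big).
$$
Thus $\mu(B_R)\leq k\,\nu(B_{R+k})$, which proves \eqref{mass}.

\medskip\noindent
\textbf{Step 3. The quadratic part.} \emph{There is $A\geq0$, with $\Gamma\subset\ker A$, such that $w:=u-p_A$ is admissible and $\ord w<2$.}

By \eqref{mass}, $\mu_{u_R}(B_r)=R^{-s-2}\mu(B_{rR})\to0$ for each $r$. So a sequence $u_{R_n}$ converges to an $L$-harmonic function bounded by $C|X|^2$. By (P3), the limit is some $p_A$. It is convex in $x$ and nonincreasing in each direction of $\Gamma$. Hence $A\geq0$ and $\Gamma\subset\ker A$. In particular, $p_A$ is a global solution that vanishes on $\Gamma$. So $w$ is admissible, $-Lw=\mu\neq0$, and $\ord w\leq2$.

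Suppose that $\ord w=2$, and let $W$ be a blow-down of $w$. By \eqref{mass}, $R^{-s}\mu(B_{rR})/\|w\|_R\to0$, so $W$ is an $L$-harmonic polynomial, homogeneous of degree two. By \eqref{green} and \eqref{mass}, the function
$$R\mapsto R^{-2}\int_{S^d} w(R\theta)W(\theta)\,d\theta$$
has derivative $O(R^{\gamma-2})$. It tends to $0$ along $R_n$, hence it is $O(R^{\gamma-1})$. Consequently
$$\langle w(R\,\cdot),W\rangle=O(R^{1+\gamma})=o(\|w\|_R).$$
This gives $\langle W,W\rangle=0$, a contradiction.

\medskip\noindent
\textbf{Step 4. The kernel of $A$ is a line.}

For $z\in\ker A$ we have $D_zu=D_zw$. Translations along $\R^d$ preserve the weight, so the gradient bound in (P1) yields
\begin{equation}\label{diff}
\|D_zu\|_R\leq C|z|R^{-1}\|w\|_{4R},\qquad z\in\ker A,\quad R\geq|z| .
\end{equation}
Choose $\kappa<1$ larger than both $\gamma_0$ and $\ord w-1$. Choose $r>0$ so that the sphere $\Sigma=\{z\in\ker A:|z|=r\}$ lies in $K$. Then fix $R$ so large that $(D_zu)(R\,\cdot)\in\CC_{\delta(\kappa)}$ for all $z\in\Sigma$.

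The continuous function $z\mapsto\langle(D_zu)(R\,\cdot),Z_0\rangle$ is negative at $re$ and positive at $-re$. If $\dim\ker A\geq2$, then $\Sigma$ is connected, and the function vanishes at some $z\in\Sigma$. As $\gamma_1>\kappa$, Lemma \ref{lem:three} and \eqref{diff} give $D_zu=0$, which is impossible.

After a rotation or reflection we therefore have
$$e=e_1,\qquad \ker A=\R e_1,\qquad \Gamma=[0,\infty)e_1 .$$

\medskip\noindent
\textbf{Step 5. The next term at infinity.} \emph{We have $\ord w=1+\beta$, and every blow-down of $w$ has the form}
\begin{equation}\label{second}
W=c\,\Phi_1+b\cdot x',\qquad c>0,\quad b\in\R^{d-1}.
\end{equation}

By \eqref{ordh} and Lemma \ref{lem:spec}(ii), $\ord h=\beta$. By \eqref{diff} and Step 3, $1+\beta\leq\ord w<2$. Lemma \ref{lem:spec}(ii) now shows that $\ord w=1+\beta$, and that $W=c\Phi_1+b\cdot x'$, with $b=0$ if $\beta>0$. Since $w$ is nonincreasing in $x_1$, \eqref{dPhi} gives $c\geq0$. It remains to exclude $c=0$ when $\beta=0$.

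Put $f_j(R)=R^{-1}\int_{S^d}w(R\theta)\theta_j\,d\theta$ for $1\leq j\leq d$. Then $f_1\leq0$, by monotonicity in $x_1$, and \eqref{green} gives
$$f_j'(R)=-R^{-s-3}\int_{B_R}x_j\,d\mu .$$
On $K$ we have $x_1-|x'|\to+\infty$ as $|x|\to\infty$, and $\mu$ has infinite mass. Hence $\int_{B_R}(x_1-|x'|)\,d\mu>0$ for large $R$. For such $R$ and $j\geq2$, it follows that $|f_j'|<-f_1'$. Thus $|f_1|$ is eventually strictly increasing, and integration gives $|f_j|\leq C|f_1|$ for large $R$. Passing to the blow-down, we get $|b|\leq Cc$. As $W\neq0$, we conclude that $c>0$.

\medskip\noindent
\textbf{Step 6. Conclusion for $d=1$.}

Here $A=0$ and $K$ is a half-line. Translate so that $K=\Gamma$. Then $u\in\CC_\delta$ for every $\delta$. Lemma \ref{lem:comp}, applied to a constant sequence, and the growth bound of Step 3 give $u=c_0\Phi_0+c_1\Phi_1$. On $\R$, the functions $\Phi_0$ and $\Phi_1$ are positive multiples of $x_-^\sigma$ and $x_-^{1+\sigma}$. A finite convex function is locally Lipschitz, so $c_0=0$, and then $c_1>0$. The same argument applies to $u_q$ with $q(x)=x$. Hence $u$ is a positive multiple of $u_q$, and \eqref{scal} finishes the proof.

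\medskip\noindent
\textbf{Step 7. Conclusion for $d\geq2$.}

Write $p=p_A$, and identify $\R^{d-1}$ with $e_1^\perp$, on which $A$ is invertible. By Proposition \ref{prop:A}, there is $M\geq0$ with $\ker M=\R e_1$ and $A(M)=A$. Let
$$v=u_q,\qquad q=1+x_1-x'\cdot Mx' .$$
Steps 2--5 apply to $v$, with the same $\Gamma$ and the same $p$. In particular, $\|u_R-p\|_1$ and $\|v_R-p\|_1$ are positive continuous functions of $R$, both of the form $R^{\beta-1+o(1)}$. We can therefore choose $R_n\to\infty$ and $\widetilde R_n\to\infty$ with
$$
\eps_n:=\|u_{R_n}-p\|_1=\|v_{\widetilde R_n}-p\|_1\to0 .
$$
Since $\beta<1/2$,
\begin{equation}\label{width}
\widetilde R_n\eps_n^2=\widetilde R_n^{\,2\beta-1+o(1)}\to0 .
\end{equation}
Along a subsequence, Step 5 gives the following limits in $L^2_{\rm loc}$, both homogeneous of degree $1+\beta$:
$$
\frac{u_{R_n}-p}{\eps_n}\to c\,\Phi_1+b\cdot x',\qquad
\frac{v_{\widetilde R_n}-p}{\eps_n}\to\tilde c\,\Phi_1+\tilde b\cdot x',\qquad c,\tilde c>0 .
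$$

We now adjust the scale and the position of the paraboloid. For $\zeta=(\lambda,t,z)\in(0,\infty)\times\R\times\R^{d-1}$, consider the global solution
$$
v_{n,\zeta}(X):=v_{\lambda\widetilde R_n}(X+te_1+\eps_nz).
$$
Since $p(X+te_1+\eps_nz)=p(X)+2\eps_nAz\cdot x'+\eps_n^2\,z\cdot Az$, we have
\begin{equation}\label{model}
\frac{v_{n,\zeta}-u_{R_n}}{\eps_n}\longrightarrow
\lambda^{\beta-1}\tilde c\,\Phi_1(\cdot+te_1)-c\,\Phi_1+\big(\lambda^{\beta-1}\tilde b-b+2Az\big)\cdot x'
\end{equation}
in $L^2(B_1)$, locally uniformly in $\zeta$.

Let $\Pi$ be the orthogonal projection of $L^2(B_1)$ onto the $(d+1)$-dimensional span of $\Phi_0,\Phi_1,x_2,\dots,x_d$. Let $H_n(\zeta)$ and $H(\zeta)$ be the images under $\Pi$ of the two sides of \eqref{model}. The $H_n$ are continuous, and $H$ is of class $C^1$ by \eqref{dPhi}. Moreover, $H$ vanishes at the point $\zeta_0=(\lambda_0,0,z_0)$ defined by
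$$\lambda_0^{\beta-1}\tilde c=c,\qquad 2Az_0=b-\lambda_0^{\beta-1}\tilde b .$$
At that point,
$$
\partial_tH=-c\,\Phi_0,\qquad
\partial_{z_j}H=2Ae_j\cdot x',\qquad
\partial_\lambda H=(\beta-1)\lambda_0^{\beta-2}\big(\tilde c\,\Phi_1+\tilde b\cdot x'\big),
$$
where $2\leq j\leq d$. These functions are linearly independent. So $H$ has nonzero Brouwer degree at $0$ on all small balls about $\zeta_0$. By uniform convergence, for large $n$ there are points $\zeta_n=(\lambda_n,t_n,z_n)\to\zeta_0$ with $H_n(\zeta_n)=0$. That is,
$$
g_n:=v_{n,\zeta_n}-u_{R_n}\qquad\text{satisfies}\qquad\Pi g_n=0 .
$$

Fix $\kappa\in(1+\beta,2)$ and let $\delta=\delta(\kappa)$. We check that $g_n\in\CC_\delta$ for large $n$. The functions $(g_n)_\pm$ are subsolutions by Lemma \ref{lem:dlvp}. The contact sets of the two solutions are
$$K/R_n\qquad\text{and}\qquad K_v/(\lambda_n\widetilde R_n)-t_ne_1-\eps_nz_n .$$
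Both lie in $N_\delta$ for large $n$, because $t_n\to0$ and $\eps_nz_n\to0$. The first contains $\Gamma$. By the formula for $q$, the second contains the point $x_1e_1$ as soon as
$$
x_1\geq-t_n+\lambda_n\widetilde R_n\eps_n^2\;z_n\cdot Mz_n ,
$$
and the right-hand side tends to $0$ by \eqref{width}. So $g_n=0$ on $\Gamma\setminus B_\delta$ for large $n$, as required.

Fix such an $n$. By Step 5, $\|u_{R_n}-p\|_R$ and $\|v_{n,\zeta_n}-p\|_R$ are $o(R^\kappa)$ as $R\to\infty$; note that translating $p$ only adds an affine function. Hence $\|g_n\|_R=o(R^\kappa)$. By Lemma \ref{lem:spec}(ii), the equation $\Pi g_n=0$ is condition (b) of Lemma \ref{lem:three}. That lemma gives $g_n=0$. So $u$ is obtained from $u_q$ by a translation and a rescaling, and the theorem follows from \eqref{scal}. \qed

\subsection{Proofs of Corollaries \ref{cor:sets}, \ref{cor:growth} and \ref{cor:riesz}}

\noindent\textbf{Proof of Corollary \ref{cor:sets}.}
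The zero sets of nonnegative polynomials of degree at most two are the empty set and the affine subspaces. The remaining sets in the list are the normal forms of $\{q\geq0\}$ for nonconstant $q\in\mathcal Q$. So the first two assertions follow from Theorems \ref{thm:exist} and \ref{thm:main}.

For the last one, by \eqref{scal} it suffices to show that $K=\{q\geq0\}$ determines $q\in\mathcal Q$ up to a factor. If $K$ contains a half-space, then $q$ is affine and this is clear. Otherwise, almost every line through an interior point $x_0$ meets $K$ in a bounded segment. The endpoints of the segment determine $q/q(x_0)$ on that line. \qed

\medskip\noindent\textbf{Proof of Corollary \ref{cor:growth}.}
We use two known results. The first is Almgren's monotonicity formula \cite{ACS,CSS}. For a global solution $u\neq0$, the frequency
$$N(R)=\frac R2\,\frac{d}{dR}\log\int_{S^d}u(R\theta)^2d\theta$$
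is nondecreasing. If its limit $N(\infty)$ is finite, then a sequence of normalized rescalings of $u$ converges to a nonzero global solution, homogeneous of degree $N(\infty)$. The second result is that no such solution has degree in $(2,2+\alpha)$. This is due to Franceschini and Savin \cite{FS} for $\alpha=1$, and to Carducci and Colombo \cite{CC} in general.

The hypothesis gives $N(\infty)\leq\kappa<2+\alpha$, hence $N\leq2$. Thus $\|u\|_R=O(R^2)$, and \eqref{growth} follows from (P1).

For $\kappa=2+\alpha$, the function $-|y|^\alpha\big(|x|^2-\frac{d}{2+\alpha}y^2\big)$ is a global solution. Its density $2\alpha|x|^2$ is not of the form $q_+^{1-\sigma}$ with $q$ concave. \qed

\medskip\noindent\textbf{Proof of Corollary \ref{cor:riesz}.}
For $R\geq1$, the average over $X\in B_R$ of the absolute value of the integrand in \eqref{renorm} is at most $CR^2(1+|t|)^{-s-2}$. For $|t|\geq2R$ this is Taylor's formula, and for $|t|<2R$ each term is estimated separately. So, under \eqref{integr}, the average of $|\widetilde U^\mu|$ over $B_R$ is $O(R^2)$.

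Assume (i), and let $\mu_1$ be the restriction of $\mu$ to a closed ball $\overline B_R$. The functions $U^{\mu_1}$ and $\widetilde U^{\mu-\mu_1}$ are lower semicontinuous, and their sum agrees with a polynomial on $S_{\mu_1}$. So the restriction of $U^{\mu_1}$ to $S_{\mu_1}$ is finite and continuous. By the continuity principle \cite[Theorem 1.7]{Land}, $U^{\mu_1}$ is continuous in $\R^{d+1}$. It belongs to $H^1_{\rm loc}$, since its weighted Dirichlet integral is a multiple of the finite Riesz energy of $\mu_1$, see \cite{CS}. As $R$ is arbitrary, $\widetilde U^\mu$ is continuous, lies in $H^1_{\rm loc}$, and satisfies $-L\widetilde U^\mu=c\mu$ with $c=c(d,s)>0$.

Extend $Q$ to an $L$-harmonic polynomial of degree at most two. Then $\widetilde U^\mu+Q$ is a global solution, and it satisfies \eqref{growth} by (P1). Theorem \ref{thm:main} gives (ii), after the constant $c$ is absorbed into $q$.

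Assume (ii). By concavity, $q\leq C(1+|x|)$, which implies \eqref{integr}. The density of $\mu$ is locally bounded, so $\widetilde U^\mu$ is continuous and lies in $H^1_{\rm loc}$. The function $Q:=cu_q-\widetilde U^\mu$ is $L$-harmonic, and the average of $|Q|$ over $B_R$ is $O(R^2)$. By (P1) and (P3), it is a polynomial of degree at most two. Now (i) follows from Theorem \ref{thm:exist}. \qed

\end{document}
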